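\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\G}{\mathsf G}
\newcommand{\eqd}{\stackrel{d}{=}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Stationary directed polymers]{A new family of stationary directed polymers \\ and a characterization by change of measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A directed polymer on $\mathbb Z^2$ with a pair $(a,b)$ of edge weights at each site is called stationary if $(a+bU/V,\,aV/U+b)$ has the law of $(U,V)$ for some non-degenerate $U$ and $V$ such that $U$, $V$ and $(a,b)$ are independent. Four stationary polymers are known, all built from beta and gamma laws.

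Chaumont and Noack proved that there are no others when $b$ is a smooth function of $a$ and the laws are regular. The case of a general pair $(a,b)$ was left open.

We show that the list is incomplete. We construct a three-parameter family of stationary polymers in which $(a,b)$ has a density and can have any finite number of moments. We then prove that, if $\E(a+b)^p<\infty$ for some $p>4$, this family and the four known models are the only ones. Nothing is assumed about densities, or about moments of $U$ and $V$. The characterization is first obtained from two regression conditions, which need moments of $U$ and $V$, and a change of measure then removes this requirement.
\end{abstract}

\maketitle

\section{Introduction}
In 2018 Chaumont and Noack \cite{CN18} studied which directed polymers on the square lattice have a stationary version with independent increments. In such a model the sites $x$ carry independent copies $(a_x,b_x)$ of a pair $(a,b)$ of positive weights, and the partition function satisfies $Z_x=a_xZ_{x-e_1}+b_xZ_{x-e_2}$. The quotients $Z_x/Z_{x-e_1}$ and $Z_x/Z_{x-e_2}$ are updated, one square at a time, by the map
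\begin{equation}\label{map}
U'=a+b\,\tfrac UV,\qquad V'=a\,\tfrac VU+b .
\end{equation}
We call $(U,V)$ an \emph{invariant pair} for $(a,b)$ if $U$ and $V$ are positive and non-degenerate, $U$, $V$ and $(a,b)$ are independent, and $(U',V')\eqd(U,V)$. The polymer is \emph{stationary} if it has an invariant pair. If independent copies of $U$ and $V$ are then placed on the two axes, the quotients along every down-right path are independent. This down-right property is the basis of the probabilistic computation of free energies and fluctuation exponents that began with \cite{S12}.

Write $\G_p$ for a gamma variable with shape $p$ and unit scale, and $\mathsf B_{p,q}$ for a beta variable. Four stationary polymers are known. They are called the beta--gamma models.
\begin{itemize}
\item The inverse gamma polymer \cite{S12}: $a=b=1/\G_\gamma$.
\item The gamma polymer \cite{CSS15,OO15}: $a=\G_\alpha$, $b=1$.
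\item The beta polymer \cite{BC17,BRS19}: $a=1-b=\mathsf B_{\alpha,\beta}$.
\item The inverse beta polymer \cite{TLD15,T16}: $a=1+b=1/\mathsf B_{\gamma,\beta}$.
\end{itemize}
Stationarity is unaffected by the rescaling $(a,b,U,V)\mapsto(\lambda_1a,\lambda_2b,\lambda_1U,\lambda_2V)$ and by the interchange of $(a,U)$ with $(b,V)$. We classify models up to these two operations.

In each of the four models $(a,b)$ lies on a line. It was proved in \cite{CN18} that there is no other stationary polymer with $b=h(a)$, under smoothness and invertibility conditions on $h$ and regularity conditions on the laws. Croydon and Sasada \cite{CS22} survey this result and its connection with classical independence characterizations. Thiery and Le Doussal \cite{TLD15} allowed an arbitrary joint law of $(a,b)$, but asked which integer moments make the model solvable by the Bethe ansatz. They started from the $q$-deformed weights of Povolotsky \cite{P13}, used positivity of variances to discard real $q$ with $|q|<1$, and also arrived at the beta--gamma models. To our knowledge, it has not been decided whether a general pair $(a,b)$ can give anything else.

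It can, and one example is elementary. Put $R=V/U$. Since $V'/U'=R$, invariance is equivalent to
\begin{equation}\label{inv}
(R,\,aR+b)\eqd(R,\,V).
\end{equation}
Let $\tau>1$, $0<\theta<\tau-1$, and consider the densities
$$
f_{a,b}(x,y)\propto\frac{(x+y)^{\tau-1}}{(1+(x+y)^\tau)^2},\qquad
f_U(u)\propto\frac{u^{\tau-\theta-1}}{1+u^\tau},\qquad
f_V(v)\propto\frac{v^{\theta}}{1+v^\tau}.
$$
For $r\ne1$ the density of $ar+b$ at $v$ is proportional to
$$
\frac1{1+v^\tau}-\frac1{1+(v/r)^\tau}\ \propto\ \frac{v^\tau}{(1+v^\tau)(1+(v/r)^\tau)}\ \propto\ v\,f_V(v)f_U(v/r),
$$
which is the conditional density of $V$ given $R=r$. So \eqref{inv} holds. The weights have all positive moments of order less than $\tau-1$.

In Section \ref{s2} we extend this example to a three-parameter family $\cH(\alpha,\beta,\gamma)$, defined through the hyperbolic gamma function (Th. \ref{exist}). In Section \ref{s3} we prove that nothing else occurs among weights with a finite moment of order greater than $4$ (Th. \ref{main}). In particular, only the beta and gamma polymers have all moments (Cor. \ref{all}), and under the same moment condition a polymer with independent non-degenerate edge weights is never stationary (Cor. \ref{indep}). We do not classify weights with heavier tails. Section \ref{heavy} shows that some moment condition on the weights is needed.

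The method of Section \ref{s3} is the one used by Piliszek and Weso{\l}owski \cite{PW18} for the Kummer and gamma laws. They replace independence by two regression conditions and turn these into recurrences for quotients of consecutive moments. The moments which this requires are supplied by tilting with a quantity that the map conserves. Here the conserved quantity is $R$. One difficulty is new. Tilting gives only a bounded interval of moments, so the recurrence determines the law only up to a periodic function. We remove this ambiguity in Th. \ref{reg} by counting complex zeros.

\section{Polymers related to the hyperbolic gamma function}\label{s2}
We first recall some special functions, see \cite{B01,R97}. Fix $\tau>0$ and put $Q=1+\tau$, $\omega=\pi/\tau$. The double gamma function $\Gamma_2$ with periods $1$ and $\tau$ is meromorphic, has no zeros, and has poles at $-j-k\tau$, $j,k\ge0$. It satisfies $\sqrt{2\pi}\,\Gamma_2(z)=\Gamma(z)\Gamma_2(z+\tau)$. For $0<p\le p'$,
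$$
\frac{d^2}{ds^2}\log\frac{\Gamma_2(p+s)}{\Gamma_2(p'+s)}=\int_0^\infty\frac{x\,e^{-sx}(e^{-px}-e^{-p'x})}{(1-e^{-x})(1-e^{-\tau x})}\,dx .
$$
By the L\'evy--Khintchine formula (compare \cite{O13}),
\begin{equation}\label{LK}
\frac{\Gamma_2(p+s)}{\Gamma_2(p'+s)},\quad \Re s>-p,\quad\text{is the Mellin transform of a positive measure.}
\end{equation}

The hyperbolic gamma function is $H(z)=\Gamma_2(z)/\Gamma_2(Q-z)$. It satisfies $zH(z)\to\sqrt\tau/(2\pi)$ as $z\to0$, and
\begin{equation}\label{Hrec}
H(z)H(Q-z)=1,\quad H(z+1)=2\sin(\omega z)H(z),\quad H(z+\tau)=2\sin(\pi z)H(z).
\end{equation}
Locally uniformly in $\sigma$,
\begin{equation}\label{Hasy}
|H(\sigma+iy)|\asymp e^{\omega|y|(\sigma-Q/2)},\qquad |y|\to\infty .
\end{equation}
We also need the star--triangle identity \cite{BRS07,KLV16}. If $\sum_{j=1}^3(x_j+y_j)=Q$ and all $x_j-s$, $y_j+s$ have positive real parts on the vertical line of integration, then
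\begin{equation}\label{star}
\frac1{i\sqrt\tau}\int\prod_{j=1}^3H(x_j-s)H(y_j+s)\,ds=\prod_{j,k=1}^3H(x_j+y_k).
\end{equation}

For $0<p<p'<Q$ we write $W\sim\cW(p,p')$ if
$$
\E\,W^t=\frac{H(p+t)H(p')}{H(p'+t)H(p)},\qquad -p<\Re t<Q-p'.
$$
This law exists, since the right-hand side is a product of two functions of type \eqref{LK}, one in $t$ and one in $-t$. It has a density by \eqref{Hasy}, and $\E\,W^t=\infty$ for real $t$ outside the stated interval. A product of independent $\cW(p,p')$ and $\cW(p',p'')$ variables is $\cW(p,p'')$.

The following standard fact will be used twice.
\begin{itemize}
\item[(P)] A function which is holomorphic and $1$-periodic in a vertical strip of width greater than $1$, and is $O(e^{c|\Im t|})$ there with $c<2\pi$, is constant.
\end{itemize}

For $0<\kappa<Q$ define
\begin{equation}\label{g}
g_\kappa(s)=\frac{2\pi}{\sqrt\tau}\,\frac{H(\kappa+s)H(-s)}{H(\kappa)\Gamma(-s)}\ \propto\ \frac{\Gamma_2(\kappa+s)\,\Gamma_2(\tau-s)}{\Gamma_2(Q-\kappa-s)\,\Gamma_2(Q+s)} .
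\end{equation}
Then $g_\kappa(0)=1$, and by \eqref{Hasy} and Stirling's formula
\begin{equation}\label{gasy}
\log|g_\kappa(\sigma+iy)|=\left(\omega(\kappa-1)-\tfrac\pi2\right)|y|+O(\log|y|).
\end{equation}

\begin{theorem}\label{exist}
Let $\alpha,\beta,\gamma>0$ with $\alpha+\beta\ge1$, and let $\tau=\alpha+\beta+\gamma-1$. There is a law $\cH(\alpha,\beta,\gamma)$ on $(0,\infty)^2$ such that, for $(a,b)\sim\cH(\alpha,\beta,\gamma)$ and $(s,t)$ near the origin,
\begin{equation}\label{Phi}
\E\,a^sb^t=\Phi(s,t):=\frac{g_\alpha(s)\,g_\beta(t)}{g_{\alpha+\beta}(s+t)} .
\end{equation}
For every $\theta\in(0,\gamma)$ the independent variables
\begin{equation}\label{UV}
1/U\sim\cW(\theta,\theta+\beta),\qquad V\sim\cW(\theta+\beta,\theta+\alpha+\beta)
\end{equation}
form an invariant pair for $(a,b)$. The law $\cH(\alpha,\beta,\gamma)$ has a density and its marginals are $\cW(\alpha,\alpha+\beta)$ and $\cW(\beta,\alpha+\beta)$. In particular, for $p>0$, $\E(a+b)^p<\infty$ if and only if $p<\gamma$.
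\end{theorem}

\begin{proof}
Note that $Q=\alpha+\beta+\gamma$.

\emph{Step 1: a criterion.} Let $(a,b)$ be any pair for which $\Phi_0(s,t)=\E\,a^sb^t$ is finite near the origin, and fix $\theta$. We claim that \eqref{UV} is invariant if and only if $\Phi_0=\Phi$.

Take $t$ imaginary and $n$ with small negative real part. The Mellin--Barnes formula for $(x+y)^n$ gives, on the line $\Re s=\frac12\Re n$,
\begin{equation}\label{MB}
\E\,(aR+b)^nR^t=\frac1{2\pi i}\int\frac{\Gamma(-s)\Gamma(s-n)}{\Gamma(-n)}\,\Phi_0(s,n-s)\,\E R^{t+s}\,ds .
\end{equation}
By \eqref{Hrec} and \eqref{g},
\begin{gather*}
\E R^{t+s}=\frac{H(\theta+t+s)H(\gamma-\theta-t-s)}{H(\theta)H(\gamma-\theta)},\\
\frac{\Gamma(-s)\Gamma(s-n)}{\Gamma(-n)}\,\Phi(s,n-s)=\frac{2\pi}{\sqrt\tau}\,\frac{H(-s)H(s-n)H(\alpha+s)H(\beta+n-s)H(\gamma-n)}{H(-n)H(\alpha)H(\beta)H(\gamma)} .
\end{gather*}
Apply \eqref{star} with $(x_j)=(0,\beta+n,\gamma-\theta-t)$ and $(y_j)=(-n,\alpha,\theta+t)$. With $\Phi$ in place of $\Phi_0$, the right-hand side of \eqref{MB} becomes
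$$
\frac{H(\theta+t)}{H(\theta+\beta+t)}\cdot\frac{H(\theta+\beta+t+n)}{H(\theta+\alpha+\beta+t+n)}\cdot\frac{H(\theta+\alpha+\beta)}{H(\theta)}=\E\,U^{-t}\,\E\,V^{t+n}=\E\,V^nR^t .
$$
So $\Phi_0=\Phi$ implies \eqref{inv}.

Conversely, assume \eqref{inv} and let $f(r)=\int\Gamma(-s)\Gamma(s-n)(\Phi_0-\Phi)(s,n-s)\,r^sds$. Then $\E f(R)R^t=0$ for all imaginary $t$, so $f(R)=0$ a.s. The integrand decays exponentially, hence $f$ is real analytic. As $R$ has a density, $f\equiv0$, and $\Phi_0=\Phi$ by Mellin inversion.

It remains to show that $\Phi$ is the Mellin transform of a positive measure. This property is symmetric in $\alpha$ and $\beta$, so Steps 2--4 cover all cases.

\emph{Step 2: $\alpha,\beta\le1$.} Put
$$
F_\kappa(s)=\frac{g_\kappa(s)}{\Gamma(\kappa+s)}\ \propto\ \frac{\Gamma_2(\tau+\kappa+s)}{\Gamma_2(Q+s)}\cdot\frac{\Gamma_2(\tau-s)}{\Gamma_2(Q-\kappa-s)} .
$$
By \eqref{LK}, near $0$ the function $F_\kappa$ is a Mellin transform if $\kappa\le1$, and $1/F_\kappa$ is one if $1\le\kappa<Q$. Therefore
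$$
\Phi(s,t)=\frac{\Gamma(\alpha+s)\Gamma(\beta+t)}{\Gamma(\alpha+\beta+s+t)}\cdot F_\alpha(s)\cdot F_\beta(t)\cdot\frac1{F_{\alpha+\beta}(s+t)}
$$
is a product of four Mellin transforms. The first corresponds to $(\mathsf B_{\alpha,\beta},1-\mathsf B_{\alpha,\beta})$.

\emph{Step 3: $\beta\le1\le\alpha$.} Let $K(s,t)=g_\alpha(s)\Gamma(t)/g_\alpha(s+t)$. With $n=s+t$,
$$
\Phi(s,t)\ \propto\ K(s,\beta+t)\cdot F_\beta(t)\cdot\frac{\Gamma_2(\tau-\beta-n)}{\Gamma_2(\tau-n)}\cdot\frac{\Gamma_2(Q+n)}{\Gamma_2(Q+\beta+n)} .
$$
Since $\tau>\beta$, the last three factors are Mellin transforms. We show that $K$ is one near $(0,\beta)$. We use the moment recurrence for exponential functionals of L\'evy processes \cite{CPY97}, together with a periodicity argument as in \cite{KP13}.

Let $\delta=\omega(\alpha-1)\in[0,\pi)$ and $c=\omega^{-1}\sin\delta$. By \eqref{Hrec},
$$
\varphi(s):=\frac{g_\alpha(s+1)}{g_\alpha(s)}=(1+s)\,\frac{\sin\omega(\alpha+s)}{\sin\omega(1+s)},
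$$
and this is positive for $-\alpha<s<\tau-\alpha$. The expansion of the cotangent gives, for $|u|<\tau$,
$$
c-\varphi(u-1)=-u\cos\delta+c\int_\R(\cosh ux-1)\sum_{k\ge1}k\tau e^{-k\tau|x|}\,dx .
$$
Hence there is a L\'evy process $\xi$ with $e^{-cv}\,\E\,e^{(1+s)\xi_v}=e^{-v\varphi(s)}$. Put $I_v=\int_0^ve^{\xi_w}dw$ and
$$
J(s,t)=\int_0^\infty e^{-cv}\,\E\big[e^{(1+s)\xi_v}I_v^{\,t-1}\big]\,dv .
$$
This is the Mellin transform of a positive measure on $(0,\infty)^2$.

Fix $s\in(-\alpha,\tau-\alpha)$. Then $J(s,1)=1/\varphi(s)$. Also $J(s,1+t)<\infty$ for small $t>0$, by $I_v\le v\exp(\sup_{w\le v}\xi_w)$ and the inequalities of H\"older and Doob. Write $I_v^t=t\int_0^ve^{\xi_w}(I_v-I_w)^{t-1}dw$ and use the independence of increments at time $w$. We get
$$
J(s,t+1)=\frac{t}{\varphi(s+t)}\,J(s,t),
$$
first for small $t>0$ by Tonelli's theorem, and then for complex $t$ with small positive real part. Thus $J(s,\cdot)$ is holomorphic in a strip $0<\Re t<1+\varepsilon$ and bounded on its closed substrips. The function $K(s,\cdot)$ satisfies the same recurrence, and $K(s,1)=1/\varphi(s)$. For small $\varepsilon$ the quotient $J/K$ is holomorphic and periodic in this strip, and it is $O(e^{\pi|\Im t|})$ by \eqref{gasy}. By (P), $J=K$ there.

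By \eqref{g}, $K$ is holomorphic in the tube over the convex set
$$
\{-\alpha<s<\tau,\ \ t>0,\ \ -Q<s+t<Q-\alpha\},
$$
which contains $(0,\beta)$. A finite abscissa of convergence of the Laplace transform of a positive measure is a singular point \cite[Ch.~II]{W41}. Applying this along segments, we obtain $J=K$ on the whole set.

\emph{Step 4: $\alpha\ge1$, $\beta>1$.} We use induction on $\lceil\beta\rceil$. By the induction hypothesis and Step 3 there are independent pairs
$$
(a',b')\sim\cH(\alpha,\beta-1,\gamma+1),\qquad (a'',b'')\sim\cH(\alpha+\beta-1,1,\gamma),
$$
both with the same $\tau$. Independently of them take independent $W_1\sim\cW(\theta,\theta+1)$, $W_2\sim\cW(\theta+1,\theta+\beta)$ and $V$ as in \eqref{UV}. Put $V_1=W_2V$ and $R=W_1V_1$. Step 1, with parameters $\theta+1$ and $\theta$ respectively, gives
$$
(V_1,V)\eqd(V_1,a'V_1+b'),\qquad (R,V_1)\eqd(R,a''R+b'').
$$
Since $W_1$ is independent of $(V_1,V)$, it follows that $(R,V)\eqd(R,a'(a''R+b'')+b')$. Moreover $1/U=W_1W_2\sim\cW(\theta,\theta+\beta)$. So \eqref{UV} is invariant for $(a'a'',a'b''+b')$, and by Step 1 this pair has Mellin transform $\Phi$.

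\emph{Step 5.} The marginals are read off from \eqref{Phi}. By \eqref{gasy}, up to logarithmic terms $\log|\Phi(ix,iy)|$ is linear on each of the six sectors cut out by the lines $y=0$, $x=0$, $x+y=0$. On these lines it equals $-\omega\beta|x|$, $-\omega\alpha|y|$ and $-\omega(1+\gamma)|x|$. Hence $\Phi(ix,iy)$ is integrable and the law has a density.
\end{proof}

\begin{remark}
The example in the Introduction is $\cH(1,1,\tau-1)$. In general, put $[x]=\sin\omega x$, $[x]_k=[x][x+1]\cdots[x+k-1]$ and $[k]!=[1]_k$. For integers $0\le k\le n<\gamma$, Eq. \eqref{Phi} gives
$$
\binom nk\,\E\,a^kb^{n-k}=\frac{[n]!}{[k]!\,[n-k]!}\,\frac{[\alpha]_k[\beta]_{n-k}}{[\alpha+\beta]_n}.
$$
Up to rescaling these are the weights of \cite{P13}, with $q=e^{2i\omega}$ on the unit circle. Formally, the beta, inverse beta, inverse gamma and gamma polymers are the limits $\gamma\to\infty$, $\alpha\to\infty$, $\alpha,\beta\to\infty$ and $\beta,\gamma\to\infty$. These limits are not used below.
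\end{remark}

\section{Characterizations related to the down-right property}\label{s3}

\subsection{Characterization through regressions}
Under \eqref{inv}, $\E(V|R)$ is linear in $R$ and $\mathrm{Var}(V|R)$ is quadratic. We begin with these two conditions alone. The result is a multiplicative analogue of the theorem of Laha and Lukacs \cite{LL60}.

\begin{theorem}\label{reg}
Let $U$ and $V$ be independent positive non-degenerate random variables. Let $R=V/U$, and assume that $\E R^t<\infty$ for $t$ in a neighbourhood of $[0,4]$. Suppose that
$$
\E(V|R)=\mu_1R+\mu_2,\qquad \mathrm{Var}(V|R)=\sigma_{11}R^2+2\sigma_{12}R+\sigma_{22},
$$
where $\mu_1,\mu_2>0$ and the symmetric matrix $(\sigma_{jk})$ is positive definite. Then there are $\alpha,\beta>0$, $\gamma>4$ and $\theta\in(0,\gamma)$ such that, after rescaling, $U$ and $V$ have the laws \eqref{UV} with $\tau=\alpha+\beta+\gamma-1$.
\end{theorem}

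\begin{proof}
By rescaling we may take $\mu_1=\mu_2=1$. Put $A(t)=\E\,U^{-t}$, $B(t)=\E\,V^t$ and $C(t)=A(t)B(t)=\E R^t$. For some $\varepsilon>0$ these functions are holomorphic and bounded in a strip containing $-\varepsilon\le\Re t\le4+\varepsilon$.

\emph{Step 1: a recurrence.} Multiplying the two conditions by $R^t$ and taking expectations, we get
\begin{align}
A(t)B(t+1)&=C(t)+C(t+1),\label{r1}\\
A(t)B(t+2)&=(1+\sigma_{22})C(t)+2(1+\sigma_{12})C(t+1)+(1+\sigma_{11})C(t+2).\label{r2}
\end{align}
The product of the left-hand sides of \eqref{r1} at $t$ and at $t+1$ equals $C(t+1)$ times the left-hand side of \eqref{r2}. Hence $\rho(t)=C(t+1)/C(t)$ satisfies
$$
\rho(t+1)=T(\rho(t)),\qquad T(x)=\frac{(1+2\sigma_{12})x+\sigma_{22}}{1-\sigma_{11}x}.
$$
The determinant of $T$ exceeds $(1+\sigma_{12})^2$. Its fixed points solve $\sigma_{11}x^2+2\sigma_{12}x+\sigma_{22}=0$, so they are non-real. Call them $\zeta$ and $\bar\zeta$, with $\Im\zeta>0$. Then $w=(\rho-\zeta)/(\rho-\bar\zeta)$ satisfies
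$$
w(t+1)=q\,w(t),\qquad |q|=1,\quad q\ne1 .
$$
This relation extends $w$ meromorphically to $\mathbb C$. We have $w(t)\overline{w(\bar t)}=1$, and $|w|=1$ exactly where $\rho\in\R\cup\{\infty\}$. Since $\log C$ is strictly convex, $\rho'>0$ on $(-\varepsilon,3+\varepsilon)$. In Steps 2 and 3 we prove that the $1$-periodic function $\ell=w'/w$ is constant.

\emph{Step 2: a bounded function with triple zeros.} In the coordinate $w$ the map $T$ is a rotation. As $t$ runs through $[0,3]$, $\rho(t)$ increases and stays in $(0,\infty)$. So the arc corresponding to $(0,\infty)$ is longer than three steps of this rotation. Consequently, for $k=1,2,3$, we have $T^k(0)\in(0,\infty)$ and $T^k(\infty)\neq\infty$.

Let $(N_j(x),D_j(x))$ be the image of $(x,1)$ under the $j$th power of the matrix of $T$, so that $T^j=N_j/D_j$. Then $C(t+j)=C(t)\,p_j(\rho(t))/p_0(\rho(t))$ for $j=0,\dots,3$, where
$$
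p_0=D_1D_2,\qquad p_1=xD_1D_2,\qquad p_2=xN_1D_2,\qquad p_3=xN_1N_2 .
$$
Since $T(0)$ and $T^2(0)$ are finite, $xN_1N_2\neq0$ at the zero of $D_2$ and $xN_1\ne0$ at the zero of $D_1$. It follows that $p_0,\dots,p_3$ are linearly independent, so they span all polynomials of degree at most $3$. Therefore
$$
P=C\,\frac{(\rho-\zeta)^3}{p_0(\rho)}\qquad\text{and}\qquad P^*=C\,\frac{(\rho-\bar\zeta)^3}{p_0(\rho)}
$$
are linear combinations of $C(t),\dots,C(t+3)$ with constant coefficients. In particular they are holomorphic and bounded for $-\varepsilon\le\Re t\le1+\varepsilon$, and $P=w^3P^*$. From $D_{j+1}(x)=D_1(x)D_j(Tx)$ and $Tx-\zeta=\mathrm{const}\cdot(x-\zeta)/D_1(x)$ we obtain
\begin{equation}\label{Pratio}
\frac{P(t+1)}{P(t)}=\mathrm{const}\cdot k(t),\qquad k=\frac{\rho}{D_3(\rho)} .
\end{equation}
As $D_3(0)\ne0$, $k$ is a non-constant real M\"obius function of $\rho$. So $k$ is real or infinite exactly where $|w|=1$.

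We also need a growth bound. Let $f\not\equiv0$ be bounded and holomorphic in the above strip, whose width exceeds $1$. Then the integral of $|f'/f|$ over a unit square at height $y$, lying in a fixed smaller strip, is $O(e^{\pi|y|})$. Indeed, $u=\log(\sup|f|/|f|)$ is non-negative and superharmonic. Its integral $m(y)$ against the first sine eigenfunction of the cross-section satisfies $m''\le\pi^2m$, whence $m(y)=O(e^{\pi|y|})$. By the Riesz decomposition, the integral of $|\nabla u|=|f'/f|$ over a square is at most a constant times the integral of $u$ over a slightly larger square. Since $3\ell=P'/P-(P^*)'/P^*$, we conclude that
\begin{equation}\label{ell}
\int_y^{y+1}\!\!\int_0^1|\ell(\sigma+iv)|\,d\sigma\,dv=O(e^{\pi|y|}).
\end{equation}

\emph{Step 3: counting zeros.} Choose $s\in(-\varepsilon,\varepsilon)$ such that $P$ and $w$ have no zeros or poles on the lines $\Re t=s$ and $\Re t=s+1$. For a meromorphic $f$ and $Y>0$, let $z_f(Y)$ be the number of zeros of $f$ with $s\le\Re t<s+1$ and $|\Im t|\le Y$, and put
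$$
h_f(Y)=\int_s^{s+1}\big(\log|f(\sigma+iY)|+\log|f(\sigma-iY)|\big)\,d\sigma .
$$
The argument principle, the Cauchy--Riemann equations and \eqref{Pratio} give, for almost every $Y$,
\begin{equation}\label{hP}
h_P'(Y)=2\pi z_P(Y)-\Delta(Y)\ge6\pi z_w(Y)-\Delta(Y),
\end{equation}
where $\Delta(Y)$ is the increment of $\arg k(s+iy)$ over $-Y\le y\le Y$.

Let $X(Y)$ be the number of $y\in[-Y,Y]$ with $|w(s+iy)|=1$. Away from these points $k$ stays in an open half-plane, so $\Delta\le\pi(X+1)$. To bound $X$, consider the $1$-periodic meromorphic function
$$
L(t)=\ell(t)-\overline{\ell(2s-\bar t)} .
$$
On the line $\Re t=s$ it equals $-2i\,\partial_y\log|w(s+iy)|$, and $L(s)\neq0$ because $\rho'(s)>0$. By Rolle's theorem $X\le z_L+1$. The poles of $L$ are simple and lie at the zeros and poles of $w$ and at their mirror images. The poles of $w$ are the conjugates of its zeros. Hence $z_{1/L}\le4z_w$, and
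$$
h_L'=2\pi(z_L-z_{1/L})\ge2\pi(z_L-4z_w).
$$
Together with \eqref{hP} this yields
$$
h_P'+\tfrac12h_L'\ge2\pi(z_w-1).
$$
Now $h_P$ is bounded above. By \eqref{ell} and Jensen's inequality, $h_L(Y)\le\mathrm{const}\cdot Y$ along a sequence $Y\to\infty$. So the non-decreasing function $z_w$ is bounded. Let $d$ be its limit.

Thus $\ell$ has finitely many poles per period. By \eqref{ell} it is a rational function of $e^{2\pi it}$ which is finite at $0$ and $\infty$. The same holds for $L$, so $z_L\le4d$ and $X\le4d+1$. The limits $\ell(\pm i\infty)$ are logarithms of $q$, hence imaginary and non-zero. Therefore $w(s+iy)$ tends to $0$ or $\infty$ as $y\to\pm\infty$, and $k$ has non-real limits. Each of the two unbounded pieces of the line then contributes less than $\pi$ to $\Delta$, and $\limsup\Delta(Y)<\pi(4d+2)$. If $d\ge1$, Eq. \eqref{hP} gives $\liminf h_P'>2\pi(d-1)\ge0$, which is impossible because $h_P$ is bounded above. So $d=0$ and $\ell$ is constant.

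\emph{Step 4: the laws.} We have shown that $w(t)=w(0)e^{2i\omega t}$, and $\omega>0$ since $\rho$ increases. Put $\tau=\pi/\omega$. On the real axis $\rho$ runs through $\R\cup\{\infty\}$ once in every period $\tau$. Let $(-\theta,\gamma-1-\theta)$ be the maximal interval containing $(-\varepsilon,3+\varepsilon)$ on which $0<\rho<\infty$. Then $\theta>0$ and $3+\theta<\gamma-1<\tau$. Moreover $\rho(-\theta-\beta)=-1$ for exactly one $\beta\in(0,\tau+1-\gamma)$. Put $\alpha=\tau+1-\gamma-\beta>0$. By \eqref{r1} and a comparison of zeros and poles,
\begin{align*}
\frac{A(t+1)}{A(t)}&=\frac{\rho}{1+\rho}=\lambda_1\frac{\sin\omega(\theta+t)}{\sin\omega(\theta+\beta+t)},\\
\frac{B(t+1)}{B(t)}&=1+\rho=\lambda_2\frac{\sin\omega(\theta+\beta+t)}{\sin\omega(\theta+\alpha+\beta+t)},
\end{align*}
with $\lambda_1,\lambda_2>0$. After another rescaling $\lambda_1=\lambda_2=1$. By \eqref{Hrec} the functions
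$$
A(t)\,\frac{H(\theta+\beta+t)}{H(\theta+t)}\qquad\text{and}\qquad B(t)\,\frac{H(\theta+\alpha+\beta+t)}{H(\theta+\beta+t)}
$$
are holomorphic and $1$-periodic for $-\varepsilon<\Re t<4+\varepsilon$. By \eqref{Hasy} they are $O(e^{\pi|\Im t|})$, since $\alpha,\beta<\tau$. So they are constant by (P), and this is \eqref{UV}.
\end{proof}

\subsection{Characterization through invariance}
We now answer the question posed in the Introduction. No assumption is made on $U$ and $V$, because a change of measure supplies the moments needed in Th. \ref{reg}. For weights on a line we use two classical results about independent non-degenerate $X$ and $Y$.
\begin{itemize}
\item Lukacs \cite{L55}: if $X,Y>0$ and $X+Y$ is independent of $X/Y$, then $X$ and $Y$ are gamma with a common scale.
\item Seshadri and Weso{\l}owski \cite{SW03}: if $X,Y\in(0,1)$ and $1-XY$ is independent of $(1-Y)/(1-XY)$, then these four variables are beta.
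\end{itemize}

\begin{theorem}\label{main}
Let $a,b>0$ and $\E(a+b)^p<\infty$ for some $p>4$. The polymer is stationary if and only if, up to rescaling and interchange, it is a beta--gamma model or $(a,b)\sim\cH(\alpha,\beta,\gamma)$ with $\alpha+\beta\ge1$. If $(a,b)\sim\cH(\alpha,\beta,\gamma)$, the invariant pairs are exactly those in \eqref{UV}.
\end{theorem}

\begin{proof}
Sufficiency is known for the beta--gamma models \cite{CN18}, and for $\cH$ it is Th. \ref{exist}. Let $(U,V)$ be an invariant pair.

\emph{Step 1: weights on a line.} The reductions in this step are essentially those of \cite{CN18,CS22}. By \eqref{map}, $a/U'+b/V'=1$. Since $U'$ and $V'$ are independent and non-degenerate, $(a,b)$ is not constant. Suppose that it lies on a line. Up to rescaling and interchange there are four cases.

If $a=b$, then $1/U'+1/V'=1/a$ is independent of $R$, so $1/a$ is gamma.

If $b=1$, then $a$ and $1/R$ are independent. Their sum $U'$ is independent of their ratio $V'-1$, so $a$ is gamma.

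If $a+b=1$, then $U'-1$ and $V'-1$ have opposite signs, and by independence these signs are non-random. Say $U'<1<V'$. For $X=1/V'$ and $Y=U'$ we have $XY=1/R$ and $(1-Y)/(1-XY)=b$, so $b$ is beta.

If $a=1+b$, take $X=1-1/U'$ and $Y=V'/(1+V')$. Then $1-XY=1/a$ and $(1-Y)/(1-XY)=1/(1+R)$, so $1/a$ is beta.

From now on the covariance matrix of $(a,b)$ is positive definite.

\emph{Step 2: the interval $\{t:\E R^t<\infty\}$ has length at least $p$.} We have $V\eqd MV+b$, where $M=a/U$ and $(M,b)$ is independent of $V$. Let $(M_j,b_j)$ be independent copies of $(M,b)$. Put $\Pi_k=M_1\cdots M_k$ and $S(x)=\sup_k\P(\Pi_k>x)$. The function $S$ is non-increasing and $S(xy)\ge S(x)S(y)$. By Fekete's lemma the limit
$$
\kappa=\lim_{x\to\infty}\frac{-\log S(x)}{\log x}\in[0,\infty]
$$
exists, and $S(x)\le x^{-\kappa}$ for $x>1$. Iterating the equation for $V$ gives $\P(V>x)\ge\P(V>\epsilon)S(x/\epsilon)$ for every $\epsilon>0$. Hence $\P(V>x)\ge x^{-\kappa-o(1)}$ if $\kappa<\infty$. Define $\kappa'$ in the same way from $U\eqd(b/V)U+a$. Since $\min(U',V')\le a+b$,
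$$
\P(U>x)\,\P(V>x)\le\P(a+b>x)=O(x^{-p}).
$$
So $\kappa+\kappa'\ge p$.

Let $0<t<t'<\min(\kappa,p)$. The sequence $(\E M^{t'})^k=\E\,\Pi_k^{t'}$ is bounded, so $\E M^{t'}\le1$. As $M$ is non-degenerate, $\E M^t<1$. It follows that $\E\,U^{-t}<\infty$, and that $V\eqd\sum_{k\ge1}\Pi_{k-1}b_k$ has a finite moment of order $t$. Thus $\E R^t<\infty$. By symmetry $\E R^{-t}<\infty$ for $0<t<\min(\kappa',p)$, and the claim follows.

\emph{Step 3: change of measure.} Choose $t_0$ such that $[t_0,t_0+4]$ lies in the interior of this interval. Let $\widetilde U$ and $\widetilde V$ be independent of each other and of $(a,b)$, with laws
$$
\P_{\widetilde U}(du)=\frac{u^{-t_0}\,\P_U(du)}{\E\,U^{-t_0}},\qquad \P_{\widetilde V}(dv)=\frac{v^{t_0}\,\P_V(dv)}{\E\,V^{t_0}} .
$$
Because $V'/U'=R$, for every bounded measurable $f$
$$
\E f(\widetilde U',\widetilde V')=\frac{\E\,f(U',V')(V'/U')^{t_0}}{\E R^{t_0}}=\frac{\E\,f(U,V)R^{t_0}}{\E R^{t_0}}=\E f(\widetilde U,\widetilde V).
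$$
So $(\widetilde U,\widetilde V)$ is also invariant. By \eqref{inv} it satisfies the assumptions of Th. \ref{reg}, with the means and the covariance matrix of $(a,b)$ as coefficients. After rescaling, it therefore has the laws \eqref{UV} with some $\alpha$, $\beta$, $\gamma>4$ and $\tilde\theta$. Undoing the tilt replaces $\tilde\theta$ by $\theta=\tilde\theta-t_0$. Since $\E\,\widetilde U^{t_0}$ and $\E\,\widetilde V^{-t_0}$ are finite, $\theta\in(0,\gamma)$. Thus $(U,V)$ has the laws \eqref{UV}.

\emph{Step 4: the law of the weights.} Suppose that $\alpha+\beta<1$. Then $\gamma>\tau>\gamma-1>3$. We use the elementary identity
$$
\sin\pi\alpha\,\sin\pi x+\sin\pi\beta\,\sin\pi(x+\alpha+\beta)=\sin\pi(\alpha+\beta)\,\sin\pi(x+\beta)
$$
with $x=\theta+t$. Combined with the last relation in \eqref{Hrec}, it gives
$$
\E\,V^\tau R^t=c_1\E R^{t+\tau}+c_2\E R^t,\qquad -\theta<\Re t<\gamma-\tau-\theta,
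$$
where $c_1=\sin\pi\alpha/\sin\pi(\alpha+\beta)$ and $c_2=\sin\pi\beta/\sin\pi(\alpha+\beta)$. By \eqref{inv}, $\E(ar+b)^\tau=c_1r^\tau+c_2$ for $\P_R$-almost every $r$. The support of $R$ accumulates at $0$ and at $\infty$, so $c_2=\E\,b^\tau$ and $c_1=\E\,a^\tau$. This contradicts $(ar+b)^\tau>(ar)^\tau+b^\tau$. Hence $\alpha+\beta\ge1$.

By \eqref{inv}, the law of $(U,V)$ determines the law of $ar+b$ for $\P_R$-almost every $r$. For $\lambda>0$ the function $r\mapsto\E\,e^{-\lambda(ar+b)}$ is analytic on $(0,\infty)$, and $R$ has a density. So the law of $(U,V)$ determines the law of $(a,b)$, and Th. \ref{exist} shows that $(a,b)\sim\cH(\alpha,\beta,\gamma)$. Finally, the marginals of a rescaled $\cH(\alpha,\beta,\gamma)$ determine $\alpha$, $\beta$, $\gamma$ and the scales. This gives the last assertion.
\end{proof}

Among weights with all moments, the known list is therefore complete.

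\begin{corollary}\label{all}
If $a$ and $b$ have finite moments of all positive orders and the polymer is stationary, then it is the beta or the gamma polymer, up to rescaling and interchange.
\end{corollary}
\begin{proof}
In the other models of Th. \ref{main}, $\E\,a^\gamma=\infty$.
\end{proof}

The next result covers the polymer with independent identically distributed weights on all edges.

\begin{corollary}\label{indep}
Let $a$ and $b$ be independent and non-degenerate, with $\E(a+b)^p<\infty$ for some $p>4$. Then the polymer is not stationary.
\end{corollary}
\begin{proof}
Such a pair does not lie on a line. For $\cH(\alpha,\beta,\gamma)$, independence and \eqref{Phi} would give $g_{\alpha+\beta}(s+t)=g_{\alpha+\beta}(s)g_{\alpha+\beta}(t)$. Then $g_{\alpha+\beta}$ would be an exponential function, but by \eqref{g} it has a pole at $-\alpha-\beta$.
\end{proof}

\subsection{Remark on heavy-tailed weights}\label{heavy}
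The moment condition in Th. \ref{main} cannot simply be dropped. Let $S_1$, $S_2$ and $\G_1$ be independent, with $S_j\eqd1/(4\G_{1/2})$, so that $\E\,e^{-\lambda S_j}=e^{-\sqrt\lambda}$. Put $(a,b)=(S_1,S_2)/\G_1$. Stability and the duplication formula give
$$
ar+b\eqd\frac{(1+\sqrt r)^2}{4\,\G_{1/2}\G_1}\eqd\frac{(1+\sqrt r)^2}{\G_1^2}.
$$
For $\theta\in(0,1)$ take independent $U=\G_\theta^{-2}$ and $V=\G_{1-\theta}^{-2}$. Then
$$
V=\frac{(1+\sqrt R)^2}{(\G_\theta+\G_{1-\theta})^2},
$$
and the sum in the denominator is exponential and independent of $R$. So \eqref{inv} holds. This pair $(a,b)$ has a density and all negative moments, so it is none of the models in Th. \ref{main}. It satisfies $\E(a+b)^p<\infty$ for $p<1/2$. We do not know the smallest order of moments under which Th. \ref{main} remains true.

\end{document}
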